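\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prob}[theorem]{Problem}
\newcommand{\CC}{\mathbb C}
\newcommand{\sph}{\widehat{\mathbb C}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Piv}{Piv}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Circ}{Circ}

\title{The trace of planar Brownian motion is conformally removable}
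\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the trace of a planar Brownian motion run for a finite time is almost surely removable for continuous $W^{1,2}$ functions, and hence conformally removable. This answers a question recorded by Liu and Zhuang. We first show, by counting von Neumann dimensions, that for a class of M\"obius invariant random continua removability is equivalent to a qualitative linking property of the complementary components. We then verify this property for the Brownian loop measure by comparing a loop soup with an independent fractal percolation.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $(B_t)_{t\ge0}$ be a planar Brownian motion. Its trace $B[0,1]$ is a continuum of zero area and Hausdorff dimension $2$, with infinitely many complementary components~\cite{MP10}. These components are bounded by SLE$_{8/3}$-type curves~\cite{LSW03}, and two of them can touch at local cut points of the path~\cite{Bur89}. This paper asks whether the components, together with the topological pattern in which they are assembled, determine the conformal structure of the Riemann sphere $\sph$.

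A compact set $K$ is \emph{conformally removable} if the only homeomorphisms of $\sph$ that are conformal off $K$ are the M\"obius maps. It is \emph{$W^{1,2}$-removable} if every continuous function on a neighborhood $U$ of $K$ that lies in $W^{1,2}(U\setminus K)$ also lies in $W^{1,2}(U)$. For a set of zero area, the second property implies the first by Weyl's lemma. Ntalampekos~\cite{Nta26} recently proved that the two are equivalent.

For random curves, removability is what makes conformal weldings unique~\cite{She16}, and it has been studied mainly for SLE$_\kappa$. It holds for $\kappa<4$ by the work of Jones and Smirnov~\cite{JS00} and Rohde and Schramm~\cite{RS05}. Kavvadias, Miller and Schoug proved it for $\kappa=4$~\cite{KMS22}, and for those $\kappa\in(4,8)$ at which the complementary components form a connected adjacency graph~\cite{KMS23}. By Gwynne and Pfeffer~\cite{GP20}, this covers $\kappa$ up to about $5.62$. In the other direction, Liu and Zhuang~\cite{LZ25} found a topological Sierpi\'nski carpet inside SLE$_\kappa$ for $\kappa$ near $8$, where the dimension of the curve is near $2$. Such carpets are never removable~\cite{Nta21}. The graph of one-dimensional Brownian motion is not removable either~\cite{DM23,Liu26}. The case of the planar Brownian trace is listed as open in~\cite[Section 8]{LZ25}. We settle it.

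\begin{theorem}\label{thm:main}
Almost surely, $B[0,1]$ is $W^{1,2}$-removable. In particular, it is conformally removable.
\end{theorem}

By~\cite{Nta21}, it follows that the trace contains no topological Sierpi\'nski carpet. By~\cite{Nta26}, it follows that the trace is countably negligible for extremal distances, and that any finite union of Brownian traces is removable, however they are coupled.

The proofs in~\cite{KMS22,KMS23} find many annuli, around the points of the curve, in which the curve has bounded complexity. Around a typical point of a Brownian path, the number of crossings of a dyadic annulus tends to infinity as the annulus shrinks. We therefore use a criterion of a different kind, which asks for no uniform estimate.

For $U$ open and $K$ compact, let $\cA(U,K)$ be the space of real continuous functions on $U$ that are harmonic in $U\setminus K$ and satisfy $\|\nabla f\|_{L^2(U\setminus K)}<\infty$. Write $\cA(K)=\cA(\sph,K)$.

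\begin{definition}\label{def:linked}
A compact set $K$ is \textbf{linked} if for all $z,w\notin K$ there is $C=C(K,z,w)<\infty$ such that $|f(z)-f(w)|\le C\|\nabla f\|_{L^2(\sph\setminus K)}$ for all $f\in\cA(K)$.
\end{definition}

The M\"obius group acts on hyperbolic space $\mathbb H^3=\CC\times(0,\infty)$, whose boundary is $\sph$. Put $o=(0,1)$.

\begin{theorem}\label{thm:criterion}
Let the M\"obius group act measurably on a standard Borel space $\Omega$, preserving a $\sigma$-finite measure $\mu$. Let $\omega\mapsto K(\omega)$ be a measurable equivariant map to the non-degenerate continua of zero area in $\sph$. Suppose that a measurable function $\Lambda:\Omega\to[0,\infty)$ satisfies the following, where $\diam_s$ is spherical diameter.
\begin{enumerate}[(H1)]
\item $\mu[\Lambda\le M,\ \diam_s K\ge d]<\infty$ for all $M,d>0$.
\item For every M\"obius map $\sigma$, $\mu[\Lambda(\omega)\le M<\Lambda(\sigma\omega)]\to0$ as $M\to\infty$.
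\item For a.e.\ $\omega$, $\Lambda(\sigma_n^{-1}\omega)\to0$ whenever $\sigma_n o$ converges to a point of $\sph\setminus K(\omega)$.
\end{enumerate}
Then $K$ is $W^{1,2}$-removable $\mu$-a.e.\ if and only if it is linked $\mu$-a.e.
\end{theorem}

If $\mu[\diam_s K\ge d]$ is finite for every $d>0$, one can take $\Lambda=0$. For the Brownian loop measure this mass is infinite, and $\Lambda$ will be the duration of the loop in the round metric. Theorem~\ref{thm:main} then reduces to the next statement, which plays the role that adjacency of components plays in~\cite{KMS23}.

\begin{theorem}\label{thm:linked}
Under the Brownian loop measure, almost every loop is linked.
\end{theorem}

The idea behind Theorem~\ref{thm:criterion} is as follows. Removability amounts to the vanishing of $\int df\wedge dg$ on $\cA(K)$. Stokes' theorem gives this for functions satisfying a few linear constraints at each location and scale where the geometry of $K$ is out of control. These places can be made arbitrarily rare. So the pairing has arbitrarily small rank in the sense of von Neumann dimension, and it must vanish. This argument is modeled on Gaboriau's theory of $\ell^2$-Betti numbers of equivalence relations~\cite{Gab02} and on the mass transport principle~\cite{AL07}.

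For Theorem~\ref{thm:linked}, we show that a loop which is not linked contains a separating ``wall''. Following the theme of~\cite{CCD88,SW12,LZ25}, we test walls against fractal percolation. An argument of Aizenman--Grimmett type~\cite{AG91} shows that walls survive the removal of a small density of boxes at every scale, provided that a sparse loop soup is added. On the other hand, no circuit in the critical loop soup survives such a removal. The latter fact uses Lupu's coupling~\cite{Lup16} and an exchange of Gaussian shifts for independent noise in the spirit of~\cite{DGRSY20}.

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:criterion} proves Theorem~\ref{thm:criterion}. Section~\ref{sec:walls} proves Theorems~\ref{thm:main} and~\ref{thm:linked} assuming Propositions~\ref{prop:fragile} and~\ref{prop:robust}. These are proved in Sections~\ref{sec:fragile} and~\ref{sec:robust}. The second one relies on Lemma~\ref{lem:thin}, which is proved in Section~\ref{sec:thin}. Section~\ref{sec:open} lists two open problems.

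\medskip
\noindent\textbf{Basic Notations.} $B(z,r)$ is an open Euclidean disk, $\mathbb D=B(0,1)$ and $Q_a=[-a,a]^2$. We write $\osc_X f=\sup_Xf-\inf_Xf$. Constants $c,C$ may change from line to line. Conditions on $K$ that quantify over $f\in\cA(U,K)$ define analytic or co-analytic sets, since $\{(K,f):f\in\cA(U,K)\}$ is Borel. Such sets are universally measurable, and we work with completed measures throughout.

\section{A dimension count on the sphere: Proof of Theorem~\ref{thm:criterion}}\label{sec:criterion}

A $W^{1,2}$-removable set of zero area is linked, by the Poincar\'e inequality and the mean value property. We prove the converse, so assume that $K$ is linked a.e. By Fubini's theorem and M\"obius invariance, $\mu[z\in K]=0$ for every $z\in\sph$.

\subsection{Mass transport}

Fix a torsion-free cocompact lattice $\Gamma$ in the M\"obius group, with a Borel fundamental domain $\mathcal D\subset\mathbb H^3$. Let $\mathbf L$ be the Hilbert space of real square-integrable $1$-forms on $\sph$. M\"obius maps act on $\mathbf L$ by push-forward. This action is isometric and commutes with the Hodge star $*$.

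If $\infty\notin K$, let $\pi_K(\infty)=(q,r)\in\mathbb H^3$, where $\overline{B(q,r)}$ is the smallest closed disk containing $K$. This rule commutes with similarities, so it extends uniquely to a M\"obius equivariant family of maps $\pi_K:\sph\setminus K\to\mathbb H^3$. The sets $U_\gamma(\omega)=\pi_{K(\omega)}^{-1}(\gamma\mathcal D)$, $\gamma\in\Gamma$, partition $\sph$ up to a set of zero area.

A \emph{section} is a measurable map $v:\Omega\to\mathbf L$. Its \emph{translates} are $v_\gamma(\omega)=\gamma\cdot v(\gamma^{-1}\omega)$ for $\gamma\in\Gamma$. Replacing $\omega$ by $\gamma\omega$ in each term gives
\begin{equation}\label{eq:mtp}
\int\sum_\gamma\|\mathbf 1_{U_1}v_\gamma\|^2\,d\mu=\int\sum_\gamma\|\mathbf 1_{U_{\gamma^{-1}}}v\|^2\,d\mu=\int\|v\|^2\,d\mu .
\end{equation}

\begin{lemma}\label{lem:dimension}
Let $v^1,\dots,v^m$ be sections that vanish outside a set $\Omega'$ of finite measure.
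\begin{enumerate}[(a)]
\item If their norms are bounded, then for a.e.\ $\omega$ the forms $\alpha$ with $\sum_{i,\gamma}\langle\alpha,v^i_\gamma(\omega)\rangle^2<\infty$ are dense in $\mathbf L$.
\item In general, let $P(\omega)$ be the orthogonal projection onto the closed span of all the $v_\gamma^i(\omega)$. Then $\int\|\mathbf 1_{U_1}P\|_{\rm HS}^2\,d\mu\le m\,\mu[\Omega']$, where $\|\cdot\|_{\rm HS}$ is the Hilbert--Schmidt norm.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:mtp} and equivariance, a.e.\ $\omega$ satisfies $\sum_{i,\gamma}\|\mathbf 1_Uv^i_\gamma\|^2<\infty$ for every finite union $U$ of cells of the partition. By Cauchy--Schwarz, every $\alpha$ supported in such a $U$ has the property in (a). These forms are dense.

For (b), rescale the sections pointwise so that $\|v^i\|\le1$. Consider the operator $T\alpha=(\langle\alpha,v^i_\gamma\rangle)_{i,\gamma}$ from $\mathbf L$ to $\ell^2(\{1,\dots,m\}\times\Gamma)$, on its maximal domain. Its graph is the orthogonal complement of the vectors $(v^i_\gamma,-\delta_{i,\gamma})$, so $T$ is closed and depends measurably on $\omega$. By (a), it is densely defined. Let $T=V|T|$ be its polar decomposition, so that $V$ is a partial isometry with $V^*V=P$.

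By uniqueness of the polar decomposition, the vectors $V^*\delta_{i,\gamma}$ are the translates of the sections $u^i=V^*\delta_{i,1}$. We have $\|u^i\|\le1$. Also $u^i=0$ off $\Omega'$, because there $\delta_{i,1}$ is orthogonal to the range of $T$. Finally,
\[ \|\mathbf 1_{U_1}P\|^2_{\rm HS}=\|\mathbf 1_{U_1}V^*\|_{\rm HS}^2=\sum_{i,\gamma}\|\mathbf 1_{U_1}u^i_\gamma\|^2, \]
and (b) follows from~\eqref{eq:mtp}.
\end{proof}

\subsection{The wedge pairing vanishes}

For $f\in\cA(K)$, we write $df\in\mathbf L$ for the differential of $f$ off $K$, extended by zero.

\begin{proposition}\label{prop:wedge}
For a.e.\ $\omega$, we have $\int df\wedge dg=0$ for all $f,g\in\cA(K(\omega))$.
\end{proposition}

\begin{proof}
Let $\cH=\cH(\omega)$ be the closure in $\mathbf L$ of $\{df:f\in\cA(K)\}$. Since $K$ is linked, for $z,w\notin K$ there is a unique $e_{z,w}\in\cH$ with
\begin{equation}\label{eq:evaluation}
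f(z)-f(w)=\langle df,e_{z,w}\rangle\qquad\text{for all }f\in\cA(K).
\end{equation}
If $df_n$ converges in $\mathbf L$, then after subtracting constants $f_n$ converges locally uniformly off $K$. So every element of $\cH$ is $df$ for a harmonic function $f$ on $\sph\setminus K$ that satisfies~\eqref{eq:evaluation}. We always use such a representative. The objects $\cH$ and $e_{z,w}$ are equivariant. They are measurable, because the distance from a fixed point of $\mathbf L\times\mathbb R$ to $\{(df,f(z)-f(w)):f\in\cA(K)\}$ has analytic sublevel sets.

\textbf{Step 1: Sampling points.} For $r=2^{-k}$, triangulate the grid $r\mathbb Z^2$ by parallel diagonals. For a vertex $v$, put $\sigma_v(z)=v+rz$. By cocompactness we can choose $\gamma_v\in\Gamma$ so that $\gamma_v^{-1}\sigma_v$ lies in a fixed compact set of M\"obius maps. (We suppress the dependence on $r$.) Hence there are finite sets $Z_0\subset\sph$ and $\Sigma\subset\Gamma$ with $1\in\Sigma$, and a constant $d_0>0$, all depending only on $\Gamma$, such that:
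\begin{enumerate}[(i)]
\item $B(v,r/10)$ contains a point $z_v\in\gamma_vZ_0$;
\item $\gamma_v^{-1}\gamma_{v'}\in\Sigma$ whenever $v$ and $v'$ are neighbors;
\item if $\dist(v,K)\le10r$ and $r\le\diam K$, then $\diam_s(\gamma_v^{-1}K)\ge d_0$;
\item each $\gamma\in\Gamma$ equals $\gamma_v$ for a bounded number of pairs $(v,r)$.
\end{enumerate}
Put $Z=\Sigma Z_0$. Then $\gamma_vZ$ contains $z_v$ and $z_{v'}$ for all neighbors $v'$ of $v$. We discard the null set of $\omega$ for which $K$ meets $\Gamma Z\cup\{\infty\}$.

\textbf{Step 2: The constraints.} Fix $\delta>0$. By (H2), we can choose $M>0$ so that
\[ \Omega_{\partial}=\{\omega:\Lambda(\omega)\le M<\Lambda(s^{-1}\omega)\text{ for some }s\in\Sigma\} \]
has measure at most $\delta$. By (H1), $\Omega_1=\{\Lambda\le M,\ \diam_sK\ge d_0\}$ has finite measure. So there is $\Omega_{\rm bad}\subset\Omega_1$ of measure at most $\delta$ such that $\max_{z,w\in Z}\|e_{z,w}\|$ is bounded on $\Omega_1\setminus\Omega_{\rm bad}$. Put $\Omega_0=\Omega_\partial\cup\Omega_{\rm bad}$.

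Let $\mathcal V\subset\cH$ be the closed span of the translates of the sections $\mathbf 1_{\Omega_0}e_{z,w}$, for $z,w\in Z$. Let $\cH_0=\cH\ominus\mathcal V$. Thus $df\in\cH_0$ means that $f$ is constant on $\gamma Z$ whenever $\gamma^{-1}\omega\in\Omega_0$. Write $P_{\cH_0}$ and $P_\cH$ for the orthogonal projections. Apply Lemma~\ref{lem:dimension}(a) to the sections $\mathbf 1_{\Omega_1\setminus\Omega_0}P_{\cH_0}e_{z,w}$, and project the resulting dense set to $\cH_0$. We find that, for a.e.\ $\omega$, a dense set of $df\in\cH_0$ satisfies
\begin{equation}\label{eq:summable}
\sum_{\gamma:\ \gamma^{-1}\omega\in\Omega_1}(\osc_{\gamma Z}f)^2<\infty .
\end{equation}

\textbf{Step 3: Stokes' theorem.} We claim that $\int df\wedge dg=0$ for $df,dg\in\cH_0$. By continuity we may assume that $f$ and $g$ satisfy~\eqref{eq:summable}. Move each vertex $v$ to $z_v$. This gives a uniformly non-degenerate triangulation of $\CC$. Let $f_r$ and $g_r$ be the piecewise affine functions that agree with $f$ and $g$ at its vertices. As $f$ and $g$ are harmonic at $\infty$, these functions are bounded and have gradients $O(|z|^{-2})$. Therefore
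\begin{equation}\label{eq:stokes}
\int_\CC df_r\wedge dg_r=0 .
\end{equation}
Call $v$ \emph{thick} if $\Lambda(\gamma_v^{-1}\omega)>M$. We split the triangles into three classes and let $r\to0$.

First take the union $\mathcal T_r$ of the triangles with a thick vertex. By (H3), $\mathcal T_r$ eventually lies in any given neighborhood of $K$. Consider an edge $vv'$ of $\partial\mathcal T_r$. The vertex $v$ is not thick but has a thick neighbor, so $\gamma_v^{-1}\omega\in\Omega_\partial$ by (ii). Hence $f(z_v)=f(z_{v'})$. Thus $f_r$ is constant along every boundary edge, and $\int_{\mathcal T_r}df_r\wedge dg_r=-\int_{\partial\mathcal T_r}g_r\,df_r=0$.

Next take the remaining triangles all of whose vertices $v$ satisfy $\dist(v,K)\le10r$. For such a vertex, $\gamma_v^{-1}\omega\in\Omega_1$ by (iii). The triangle contributes at most $C\osc_{\gamma_vZ}f\cdot\osc_{\gamma_vZ}g$ in absolute value. By (iv) and~\eqref{eq:summable}, these contributions are summable over all scales together. So their total at scale $r$ tends to $0$.

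Any other triangle lies in a disk $B(v,2r)$ with $B(v,10r)\cap K=\emptyset$. On it, the mean value property bounds $|\nabla f_r|$ by a constant times the Hardy--Littlewood maximal function of $|\nabla f|\mathbf 1_{\CC\setminus K}$, which is in $L^2$. The same holds for $g$. Every point off $K$ eventually lies in this third class, and $\nabla f_r\to\nabla f$, $\nabla g_r\to\nabla g$ a.e. By dominated convergence, the contribution of this class tends to $\int df\wedge dg$. The claim now follows from~\eqref{eq:stokes}.

\textbf{Step 4: The rank is zero.} Let $\Psi=P_\cH*P_\cH$. By Step 3, $\Psi\cH_0\subset\mathcal V$. So the range of $\Psi$ lies in $\mathcal V+\Psi\mathcal V$. This is contained in the closed span of the translates of the $2|Z|^2$ sections $\mathbf 1_{\Omega_0}e_{z,w}$ and $\mathbf 1_{\Omega_0}\Psi e_{z,w}$. If $P$ is the projection onto the closure of the range of $\Psi$, Lemma~\ref{lem:dimension}(b) gives
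\[ \int\|\mathbf 1_{U_1}P\|_{\rm HS}^2\,d\mu\le4|Z|^2\delta . \]
Neither $P$ nor $Z$ depends on $\delta$, so $\mathbf 1_{U_1}P=0$ a.e. By equivariance $\mathbf 1_{U_\gamma}P=0$ for all $\gamma$. Hence $\Psi=0$ a.e., which proves the proposition.
\end{proof}

\subsection{Concluding: Proof of Theorem~\ref{thm:criterion}}

Fix a linked $K$ satisfying the conclusion of Proposition~\ref{prop:wedge}. Let $h$ be continuous on $\sph$ with finite Dirichlet energy off $K$. Define $\widetilde h$ to be $h$ on $K$, and the solution of the Dirichlet problem with these boundary values off $K$. Since $K$ is a continuum, Beurling's estimate shows that $\widetilde h$ is continuous. By the Dirichlet principle, $\widetilde h\in\cA(K)$ and $h-\widetilde h$ lies in the closure of $C_c^\infty(\sph\setminus K)$ in $W^{1,2}(\sph)$. After multiplying by a cutoff function, it therefore suffices to show that every $f\in\cA(K)$ lies in $W^{1,2}(\sph)$.

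For smooth $\chi$ we have $\int df\wedge d(\chi-\widetilde\chi)=0$, because $df$ is closed off $K$. Proposition~\ref{prop:wedge} gives $\int df\wedge d\widetilde\chi=0$. So $df$ is weakly closed on the sphere, and $df=du$ for some $u\in W^{1,2}(\sph)$, which is harmonic off $K$. It remains to see that the locally constant function $f-u$ on $\sph\setminus K$ is constant.

Take smooth $\chi_n\to u$ in $W^{1,2}(\sph)$. The form $d\widetilde\chi_n$ is the projection of $d\chi_n$ onto the orthogonal complement of $dC_c^\infty(\sph\setminus K)$, and this complement contains $du$. Hence $d\widetilde\chi_n\to du=df$. For $z,w\notin K$, the difference $\widetilde\chi_n(z)-\widetilde\chi_n(w)$ tends to $u(z)-u(w)$ by the Poincar\'e inequality and the mean value property. It tends to $f(z)-f(w)$ because $K$ is linked. So $f-u$ is constant a.e. \qed

\section{Walls in Brownian loops}\label{sec:walls}

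\subsection{Preliminaries on Brownian loops}\label{subsec:prelim}

From now on, $\mu=\int_\CC\int_0^\infty(2\pi t^2)^{-1}\PP^t_{z,z}\,dt\,dz$ is the Brownian loop measure~\cite{LW04}, where $\PP^t_{z,z}$ is the law of a Brownian bridge of duration $t$. It is conformally invariant as a measure on unrooted loops.

\begin{proof}[Proof of Theorem~\ref{thm:main} given Theorem~\ref{thm:linked}]
By conformal invariance~\cite{LW04,APPS22}, $\mu$ is M\"obius invariant and agrees up to time change with the loop measure of the round sphere. The latter is $\int_0^\infty t^{-1}\tau(t)\,\PP^t\,dt$. Here $\tau(t)$ is the trace of the heat kernel, which tends to $1$ as $t\to\infty$, and $\PP^t$ is the law of a spherical bridge of duration $t$ with a uniform root. Encode a loop by $\omega=(K,\mathfrak m)$, its trace and its spherical occupation measure. Let $\Lambda(\omega)$ be the mass of $\mathfrak m$. Then $\Lambda(\sigma\omega)=\int J_\sigma\,d\mathfrak m$, where $J_\sigma$ is the spherical Jacobian of $\sigma$.

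Condition (H1) holds because $\int_0^Mt^{-2}e^{-c/t}\,dt<\infty$. Condition (H3) holds because $J_{\sigma_n^{-1}}$ is the Poisson kernel of $\mathbb H^3$ at $\sigma_no$, which tends to $0$ uniformly on $K$. For (H2), note that $J_\sigma$ is at most $C=C(\sigma)$ and has average $1$ on the sphere. On $[0,t-1]$, the bridge has bounded density with respect to stationary spherical Brownian motion. By the ergodic theorem, $\Lambda(\sigma\omega)/\Lambda(\omega)\to1$ in $\PP^t$-probability as $t\to\infty$. By dominated convergence,
\[ \mu[\Lambda(\omega)\le M<\Lambda(\sigma\omega)]=\int_{1/C}^1\tau(uM)\,\PP^{uM}\Big[\frac{\Lambda(\sigma\omega)}{\Lambda(\omega)}>\frac1u\Big]\frac{du}u\longrightarrow0 . \]

By Theorems~\ref{thm:criterion} and~\ref{thm:linked}, $\mu$-a.e.\ loop is $W^{1,2}$-removable. By scaling, so is a.s.\ a bridge of duration $2$. Removability passes to compact subsets, and the first half of this bridge has a law equivalent to that of $(B_t)_{t\le1}$.
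\end{proof}

A \emph{soup of intensity $\lambda$} in a domain is a Poisson process with intensity $\lambda\mu$, restricted to the loops in that domain. A \emph{cluster} of a family of loops is the union of a maximal subfamily in which any two loops are joined by a finite chain of intersecting loops.

Let $D=B(0,5)$ and $D^+=B(0,6)$. A \emph{strand} with endpoints $x\in\partial D$ and $y\in\partial D^+$ is the trace of a Brownian motion from $x$, stopped on $\partial D^+$ and conditioned to exit at $y$. The strands \emph{of} a loop or path that is not contained in $D^+$ are defined by following it from a point outside $D^+$: each one starts on the next hit of $\overline D$ and ends on the following hit of $\partial D^+$. We use the standard Markov property that, given the remaining pieces of a Brownian loop or path, its strands are independent and have the above laws.

Let $\xi$ be a radial SLE$_2$ from $1$ to $0$ in $\mathbb D$, which is a simple arc. Let $\cM$ be an independent soup of intensity $1$ in $\mathbb D$. Put
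\begin{equation}\label{eq:beta}
\beta=\xi\cup\bigcup\{\ell\in\cM:\ell\cap\xi\ne\emptyset\}.
\end{equation}
By Sapozhnikov and Shiraishi~\cite[Theorem 1.1]{SS18}, together with~\cite{LSW04} and rotation invariance, $\beta$ has the law of the trace of a Brownian motion from $0$ conditioned to exit $\mathbb D$ at $1$. So a strand has the law of $\sigma(\beta)$, where $\sigma:\mathbb D\to D^+$ is the M\"obius map with $\sigma(0)=x$ and $\sigma(1)=y$. These maps form a compact family $\mathfrak S$.

\subsection{Fences and walls}

\begin{definition}\label{def:fence}
Let $K\subset\CC$ be compact. An annulus $A=\{r<|z-q|<R\}$ with $r>0$ is \textbf{fenced} if there is $C<\infty$ such that
\[ \inf_J\osc_Jf\le C\|\nabla f\|_{L^2(A\setminus K)}\qquad\text{for all }f\in\cA(A,K), \]
where $J$ ranges over Jordan curves in $A$ that surround $q$. Let $W_d(K)$ be the complement of the union of the inner disks $B(q,r)$ of all fenced annuli with $R<d$. A \textbf{wall} of $K$ is a continuum contained in $W_d(K)$ for some $d>0$. A point is \textbf{tame} if it lies in no $W_d(K)$.
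\end{definition}

We record some direct consequences of the definition. The set $W_d(K)$ is a compact subset of $K$, and annuli with rational parameters suffice to define it. It grows when $K$ grows or $d$ decreases. Whether $p\in W_d(K)$ depends only on $K\cap B(p,2d)$. In particular, we have the following \emph{locality}: a wall $X$ of $K$ is also a wall of $K'$ if $K\cap U\subset K'$ for some neighborhood $U$ of $X$. Finally, $p$ is tame exactly when it is the center of arbitrarily small fenced annuli. Tame points and walls are preserved by conformal maps defined near them.

\begin{lemma}\label{lem:separate}
If $K$ is not linked, then $\CC\setminus W_d(K)$ has a bounded component for some $d>0$.
\end{lemma}

\begin{proof}
Suppose that every $\CC\setminus W_d(K)$ is connected. Two points in the same component of $\sph\setminus K$ always satisfy the inequality in Definition~\ref{def:linked}, so it suffices to consider $z,w\in\CC\setminus K$. Choose $d$ so that $B(z,4d)$ and $B(w,4d)$ miss $K$. Join $z$ to $w$ by a path that avoids $W_d(K)$, and cover this path by the inner disks of finitely many fenced annuli with $R<d$.

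Given $f\in\cA(K)$, choose a nearly optimal Jordan curve in each of these annuli. The closed Jordan domains bounded by these curves cover the path. Keep only the domains that are maximal under inclusion. If two of them meet, then so do their boundaries. We obtain a chain of intersecting curves, the first in $B(z,2d)$ and the last in $B(w,2d)$. Adding their oscillations, and using the gradient estimate for harmonic functions near $z$ and $w$, we get $|f(z)-f(w)|\le C\|\nabla f\|_{L^2(\sph\setminus K)}$ with $C$ independent of $f$.
\end{proof}

\subsection{Setting up the fractal percolation}

Put $r_k=10^{-k}$. A \emph{box of generation $k\ge1$} is a set $b=z+r_kQ_2$ with $z\in r_k\mathbb Z^2$. Given $N\ge0$ and $\epsilon\in[0,1/2]$, declare each box of generation at most $N$ to be a \emph{hole} with probability $\epsilon$, independently of each other and of everything else. Let $\mathbb A=Q_3\setminus\operatorname{int}Q_2$ and $H_0=\CC\setminus\operatorname{int}\mathbb A$. Let $H$ be the union of $H_0$ and all the holes. A \emph{crossing} is a path from the point $0$ to the point $7$. For a random compact set $K$, define the event
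\[ \cE=\{\text{for some }d>0,\text{ every crossing meets }W_d(K)\setminus H\}. \]
It is increasing in $K$ and decreasing in $H$. Let $p(n)$ be the infimum, over all choices of endpoints, of $\PP[\cE]$ when $K$ is a union of $n$ independent strands and there are no holes.

\begin{lemma}\label{lem:many}
If Theorem~\ref{thm:linked} fails, then $p(n)\to1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:separate} and the invariance of $\mu$ under similarities, there are $R>1$ and a set $\mathcal C$ of loops in $B(0,R)$ with $\mu[\mathcal C]>0$ and the following property. For each $\ell\in\mathcal C$, the disk $\mathbb D$ lies in a bounded component of $\CC\setminus W_d(\ell)$ for some $d$. Put $\rho=1/(4R)$, and cover $\partial Q_{5/2}$ by finitely many disks $B(q_i,\rho)$ centered on it.

Radial SLE$_2$ meets any given open subset of $\mathbb D$ with positive probability. By Fatou's lemma and compactness, the probability that $\sigma(\xi)$ meets $B(q_i,\rho)$ is bounded below over $\sigma\in\mathfrak S$. On this event, $\sigma(\xi)$ meets every loop of $q_i+\rho\,\mathcal C$. By~\eqref{eq:beta}, each strand therefore contains such a loop with probability at least some $c>0$. With probability tending to $1$, the union of $n$ strands contains one for every $i$. Then $\cE$ occurs, since every crossing meets some $B(q_i,\rho)$.
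\end{proof}

The next proposition, proved in Section~\ref{sec:fragile}, says that holes of any positive density destroy all circuits in the critical loop soup.

\begin{proposition}\label{prop:fragile}
Fix $\epsilon>0$ and consider a soup of intensity $1/2$ in $B(0,7)$. Let $\mathcal G_N$ be the event that some finite union of its loops contains a compact set $X\subset\mathbb A$ that separates $0$ from $\infty$ and avoids the interior of every hole. Then $\PP[\mathcal G_N]\to0$ as $N\to\infty$.
\end{proposition}

The following proposition, proved in Section~\ref{sec:robust}, says that walls would survive.

\begin{proposition}\label{prop:robust}
Suppose that $p(n)\to1$. There are $C_1<\infty$ and $\epsilon_0>0$ such that the following holds for all $\epsilon\le\epsilon_0$ and $N,n\ge0$. Let $K$ be the union of $n$ independent strands with arbitrary endpoints, and of the loops of diameter at least $r_N$ in an independent soup in $D^+$ of intensity $\lambda=C_1\epsilon$. Then $\PP[\cE]\ge p(n)-C_1\epsilon$.
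\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:linked} given Propositions~\ref{prop:fragile} and~\ref{prop:robust}]
Suppose that the theorem fails. By Lemma~\ref{lem:many}, we can fix $n$ with $p(n)\ge3/4$, and $\epsilon\in(0,\epsilon_0]$ with $C_1\epsilon\le1/4$. With some probability $c>0$, the loops of a soup of intensity $1/2$ in $B(0,7)$ have at least $n$ strands. The loops contained in $D^+$ are independent of these strands and dominate a soup of intensity $C_1\epsilon$. By Proposition~\ref{prop:robust}, with probability at least $c/2$ the event $\cE$ holds for a finite union $K$ of loops. The closure of $W_d(K)\setminus H$ is then a set $X$ as in Proposition~\ref{prop:fragile}. So $\PP[\mathcal G_N]\ge c/2$ for all $N$, a contradiction.
\end{proof}

\section{Holes in the critical loop soup: Proof of Proposition~\ref{prop:fragile}}\label{sec:fragile}

Fix $m\ge N$. Let $\varphi$ be the Gaussian free field with zero boundary values on the metric graph of $r_m\mathbb Z^2\cap Q_{10}$, and let $(\cdot,\cdot)_\nabla$ be its Cameron--Martin inner product. The \emph{core} of a box $z+r_kQ_2$ is $z+r_kQ_1$. Let $A_t$ be the event that the metric graph contains a closed path in $Q_4\setminus Q_1$ that winds around $0$, avoids the cores of all holes, and on which $\varphi>t$. Put $\theta(t,\epsilon)=\PP[A_t]$. Constants in this section do not depend on $m$, $N$, $t$ or $\epsilon$.

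\textbf{Step 1: Passing to the metric graph.} We claim that
\begin{equation}\label{eq:to-lattice}
\PP[\mathcal G_N]\le2\liminf_{m\to\infty}\theta(0,\epsilon).
\end{equation}
By~\cite{LT07}, the Brownian soup can be coupled with the random walk loop soups of intensity $1/2$ so that the following holds. Each Brownian loop is the uniform limit in probability, as $m\to\infty$, of a corresponding random walk loop.

On $\mathcal G_N$, cut the finitely many loops involved into arcs of diameter less than $r_N/10$, at rational fractions of their durations. Some cyclic sequence of arcs that meet $X$, each arc meeting the next, winds around $0$. Indeed, otherwise $\log z$ would have a continuous branch on $X$, and $X$ would not separate $0$ from $\infty$.

Almost surely, whenever two such arcs meet, slightly longer arcs meet in a way that persists under small uniform perturbations. This is clear if they share a time on the same loop. Otherwise it holds because a Brownian path, on first hitting a given curve, immediately surrounds the hitting point by small loops that are stable under perturbation; compare~\cite{Lup19}. So on $\mathcal G_N$, up to an event of vanishing probability, the random walk loops contain a closed path that winds around $0$ and stays within distance $r_N/2$ of $X$. This path avoids all cores of holes.

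By Lupu's coupling~\cite{Lup16}, every cluster of random walk loops lies in a sign cluster of $\varphi$, and the signs are fair coin flips independent of the loops. This gives~\eqref{eq:to-lattice}.

\textbf{Step 2: High levels.} For $T>0$, let $\mathcal K$ be the closure of the set of points joined to the boundary within $\{\varphi<T\}$. On $A_T$, the set $\mathcal K$ misses $Q_1$. When it does, the strong Markov property~\cite{Lup16} shows that the conditional mean of $\varphi$ given $\mathcal K$ equals $T$ throughout $Q_1$. The average of $\varphi$ over the vertices of $Q_1$ has bounded variance. Hence
\begin{equation}\label{eq:high}
\theta(T,0)\le C/T^2 .
\end{equation}

\textbf{Step 3: A differential inequality.} Fix $1\le k\le N$. For each box $b$ of generation $k$ centered at a point $z\in Q_4$, let $\psi_b$ be the product tent function that equals $1$ at $z$ and is supported on the core of $b$. Then $\sum_b\psi_b=1$ on $Q_4$. The Gaussian variables $Y_b=(\varphi,\psi_b)_\nabla$ have bounded variances. By the Cameron--Martin formula,
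\[ -\partial_t\theta=\sum_b\EE[\mathbf 1_{A_t}Y_b]. \]
Let $A_t^b\subset A_t$ be the event that $A_t$ still occurs when $b$ is made a hole. It depends on $\varphi$ only where $\psi_b=0$. Since $\EE[Y_b\varphi(x)]=\psi_b(x)$, it is independent of $Y_b$. Splitting according to whether $|Y_b|\le C\sqrt k$, we get
\[ \EE[\mathbf 1_{A_t}Y_b]=\EE[\mathbf 1_{A_t\setminus A_t^b}Y_b]\le C\sqrt k\,\PP[A_t\setminus A^b_t]+1000^{-k}. \]
There are at most $C100^k$ such boxes. By Russo's formula, the sum of $\PP[A_t\setminus A_t^b]$ over the boxes of all generations up to $N$ is at most $-\partial_\epsilon\theta$. We sum over $b$, divide by $\sqrt k$, and sum over $k\le N$. This yields
\[ \sqrt N\,(-\partial_t\theta)\le C(1-\partial_\epsilon\theta). \]
Now integrate over $[0,T]\times[0,\epsilon]$, and use~\eqref{eq:high} and the monotonicity of $\theta$ in $\epsilon$:
\[ \theta(0,\epsilon)\le\frac C{T^2}+\frac{CT}{\epsilon\sqrt N}. \]
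Taking $T=N^{1/6}$ and applying~\eqref{eq:to-lattice} completes the proof. \qed

\section{Trading loops for holes: Proof of Proposition~\ref{prop:robust}}\label{sec:robust}

The next lemma is what distinguishes walls from arbitrary continua in the trace. A strand cannot be broken by a change of measure, but its walls can. The proof is given in Section~\ref{sec:thin}.

\begin{lemma}\label{lem:thin}
There is $\lambda_0>0$ such that for every $n\ge1$ and $\delta>0$ there is $C_0=C_0(n,\delta)\ge1$ with the following property. Let $K$ be the union of at most $n$ independent strands with arbitrary endpoints, and of the loops of diameter at least $\rho$ in an independent soup in $D^+$ of intensity $\lambda\le\lambda_0$. Here $\rho>0$ is arbitrary. Then $K$ can be coupled with a compact set $K'\subset K$ such that $\operatorname{Law}(K')\le C_0\operatorname{Law}(K)$ and
\[ \PP[K'\text{ has a wall of diameter at least }1]\le\delta . \]
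\end{lemma}

\subsection{Pivotal boxes}

Only boxes that meet $\mathbb A$ affect $\cE$, and $b$ always denotes such a box below. For $b=z+r_kQ_2$, put
\[ b^+=z+r_kQ_3,\qquad D_b=z+r_kD,\qquad D_b^+=z+r_kD^+ . \]
Note that $b^+\subset D_b$ and that $b^+$ contains neither $0$ nor $7$. For $k\ge2$, the \emph{parent} $b'$ is the box of generation $k-1$ whose center is nearest to $z$, with ties broken by rounding down. Then $b'\supset z+r_kQ_{15}$, and each box has at most $100$ children.

Let $H_{<k}$ be the union of $H_0$ and the holes of generation less than $k$. Define
\begin{align*}
\cE^-(b)&=\{\text{for some }d,\text{ every crossing meets }W_d(K)\setminus(H\cup b)\},\\
\cE^+(b)&=\{\text{for some }d,\text{ every crossing meets }(W_d(K)\setminus(H\cup b))\cup(b\setminus H_{<k})\}.
\end{align*}
Then $\cE^-(b')\subset\cE^-(b)\subset\cE\subset\cE^+(b)\subset\cE^+(b')$. Put
\[ \Piv(b)=\cE^+(b)\setminus\cE^-(b),\qquad\Cl(b)=\cE^+(b)\setminus\cE, \]
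so that $\Cl(b)\subset\Piv(b)\subset\Piv(b')$.

Let $\Circ(b)$ be the event that both of the following hold:
\begin{enumerate}[(i)]
\item no hole of generation $k$ meets $b^+$;
\item for some $d$, every path from $b$ to $\CC\setminus b^+$ meets $W_d(K)$ at a point of $b^+\setminus b$ that lies in no hole of generation greater than $k$.
\end{enumerate}

\begin{lemma}\label{lem:circ}
The events $\Circ(b)$ and $\Piv(b)$ are disjoint.
\end{lemma}

\begin{proof}
Assume that $\Circ(b)$ occurs and $\cE^-(b)$ does not. For every small $d$, some crossing avoids $W_d(K)\setminus(H\cup b)$. Suppose that it visits $b$. By (ii), it meets $W_d(K)$ in $b^+\setminus b$, outside the holes of generation greater than $k$, both before its first visit and after its last one. These two points lie in $H$, and so by (i) they lie in $H_{<k}$.

The set $H_{<k}$ is a union of closed cells of the grid $r_{k-1}\mathbb Z^2$. Since $b^+$ has side length less than $r_{k-1}$, all cells that meet $b^+$ have a common point. So we can replace the part of the crossing between the two points by a path in $H_{<k}$. In all cases we obtain a crossing that also avoids $b\setminus H_{<k}$. Hence $\cE^+(b)$ fails.
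\end{proof}

\subsection{The differential inequality}

We choose the constants in the following order. Let $\delta=1/400$, and take $n_0$ with $p(n_0)\ge1-\delta/2$. Let $C_0=C_0(n_0,\delta)$ be given by Lemma~\ref{lem:thin}. Put $\delta_1=\delta/(100C_0)$, and take $n_1\ge1$ with $p(n_1)\ge1-\delta_1/2$. The constant $C_1$ is defined in~\eqref{eq:AG} below and depends only on these choices. Finally, take $\epsilon_0$ so that $C_1\epsilon_0\le\lambda_0$ and $(C_1+121)\epsilon_0\le\delta_1/2$.

We argue by induction on $N$. For $N=0$ there are no holes and the claim is clear. Assume it for all smaller values of $N$. Fix the endpoints of the $n$ strands, and let $\vartheta(\lambda,\epsilon)=\PP[\cE]$. This is a smooth function, since the loop intensity has finite mass and only finitely many boxes matter. We estimate its derivatives at a point where $\lambda=C_1\epsilon$ and $\epsilon\le\epsilon_0$.

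\textbf{Step 1: Conditioning.} Let $b$ have generation $2\le k\le N$, so that $D_b^+$ is compactly contained in $D$. Define \emph{$b$-strands} as in Section~\ref{subsec:prelim}, using the pair $(D_b,D_b^+)$. Let $\cF_b$ be generated by the paths and loops not contained in $D_b^+$, with their $b$-strands erased, and by the status of every box except those of generation at least $k$ that meet $b^+$. Everything that $\cF_b$ does not record lies in a compact subset of the interior of $b'$. By locality, $\cE^\pm(b')\in\cF_b$.

Let $K_b$ be the union of the $b$-strands and the loops contained in $D_b^+$. It agrees with $K$ in $D_b$. Given $\cF_b$, the set $K_b$ and the holes of generation greater than $k$ that meet $b^+$ form a rescaled copy of our model, with $N-k$ in place of $N$. The event $\cE$ for this copy implies condition (ii) of $\Circ(b)$. Exactly $121$ boxes of generation $k$ meet $b^+$. If there are $n_b$ $b$-strands, the induction hypothesis therefore gives
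\begin{equation}\label{eq:circ}
\PP[\Circ(b)^c\mid\cF_b]\le1-p(n_b)+(C_1+121)\epsilon .
\end{equation}

\textbf{Step 2: Breaking the walls near a pivotal box.} We claim that
\begin{equation}\label{eq:piv}
\PP[\Piv(b)]\le\delta\,\PP[\Piv(b')]+C_0\,\PP[\Cl(b')] .
\end{equation}
Condition on $\cF_b$. We may assume that $\Piv(b')$ occurs. If $n_b\ge n_0$, then $\Piv(b)$ has conditional probability at most $\delta$, by Lemma~\ref{lem:circ} and~\eqref{eq:circ}.

If $n_b<n_0$, apply Lemma~\ref{lem:thin} to $K_b$, independently of the holes. Let $K'\subset K$ be the configuration in which $K_b$ is replaced by $K_b'$. Suppose that $\Piv(b)$ occurs for $K$, and that $K_b'$ has no wall of diameter at least $r_k$. Fix $d>0$. As $\cE^-(b)$ fails, some crossing avoids $W_d(K')\setminus(H\cup b)$. By locality, no continuum in $W_d(K')\cap b^+$ joins $b$ to $\partial b^+$. So some Jordan curve in $b^+\setminus b$ surrounds $b$ and avoids $W_d(K')$. Rerouting along this curve gives a crossing that avoids $W_d(K')\setminus H$. Thus $\cE$ fails for $K'$, while $\cE^+(b')\in\cF_b$ still holds. In other words, $\Cl(b')$ occurs for $K'$. By Lemma~\ref{lem:thin},
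\[ \PP[\Piv(b)\mid\cF_b]\le\delta+C_0\PP[\Cl(b')\mid\cF_b], \]
and~\eqref{eq:piv} follows.

\textbf{Step 3: Adding one loop.} Let $\nu_b$ be the normalized restriction of $\mu$ to the loops in $B(z,7r_k)$ that have at least $n_1$ $b$-strands. By scaling, the normalizing constant is a positive finite number depending only on $n_1$. These loops lie in $D^+$ and have diameter between $r_k$ and $14r_k$. Hence $\sum_b\nu_b\le C(n_1)\mu$, where the sum is over generations $2,\dots,N$.

Sample $\ell$ from $\nu_b$, independently of everything else. The argument for~\eqref{eq:circ}, applied to the $b$-strands of $\ell$, shows that given $\cF_b$ the event $\Circ(b)$ fails for $K\cup\ell$ with probability at most $\delta_1$. If $\Cl(b)$ occurs for $K$ and $\Circ(b)$ occurs for $K\cup\ell$, then $\cE$ occurs for $K\cup\ell$ by Lemma~\ref{lem:circ}. Since $\Cl(b)\subset\Piv(b')\in\cF_b$, we obtain
\begin{equation}\label{eq:cl}
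\PP[\Cl(b)]\le\delta_1\PP[\Piv(b')]+\int\PP[\cE\text{ fails for }K\text{ and holds for }K\cup\ell]\,d\nu_b(\ell).
\end{equation}
By Russo's formula for Poisson processes, the integrals in~\eqref{eq:cl} sum over $b$ to at most $C(n_1)\partial_\lambda\vartheta$.

\textbf{Step 4: Summation.} Let $I=\sum_b\PP[\Piv(b)]$, a finite sum over generations $1,\dots,N$. Let $C_*$ be the number of boxes of generations $1$ and $2$ that meet $\mathbb A$. We apply~\eqref{eq:piv} to the boxes of generation at least $3$, and~\eqref{eq:cl} to their parents:
\[ I\le C_*+100\,\delta I+100\,C_0\big(100\,\delta_1I+C(n_1)\partial_\lambda\vartheta\big)=C_*+\tfrac12I+100\,C_0C(n_1)\,\partial_\lambda\vartheta . \]
By Russo's formula, $-\partial_\epsilon\vartheta=(1-\epsilon)^{-1}\sum_b\PP[\cE\setminus\cE^-(b)]\le2I$. Therefore
\begin{equation}\label{eq:AG}
-\partial_\epsilon\vartheta\le C_1(1+\partial_\lambda\vartheta),\qquad\text{where }C_1:=4C_*+400\,C_0C(n_1).
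\end{equation}
This says that $\frac d{d\epsilon}\vartheta(C_1\epsilon,\epsilon)\ge-C_1$ on $[0,\epsilon_0]$. Since $\vartheta(0,0)\ge p(n)$, the induction is complete. \qed

\section{Thinning Brownian strands: Proof of Lemma~\ref{lem:thin}}\label{sec:thin}

We will remove all large loops from the soup and from the decomposition~\eqref{eq:beta}. The remaining set stays close to a few simple arcs, and tame cut points prevent a wall from running along these arcs. In Sections~\ref{subsec:sparse} and~\ref{subsec:gate} and in Lemma~\ref{lem:one-strand}, $\cL$ is a soup in $\mathbb D$ of small intensity $\lambda$, independent of $(\xi,\cM)$.

\subsection{Sparse loop soups}\label{subsec:sparse}

The next lemma is a version of the comparison with fractal percolation in~\cite{SW12}. For a dyadic square $S$ of side length $|S|$, let $tS$ be the open concentric square of side length $t|S|$. Call $S$ \emph{clear} if the loops of $\cL$ contained in $5S$ form no cluster of diameter greater than $|S|/10$. This is a decreasing event.

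\begin{lemma}\label{lem:sparse}
For all sufficiently small $\lambda$, the following hold.
\begin{enumerate}[(a)]
\item Every dyadic square is clear with probability at least $1-C\lambda$.
\item Almost surely, the maximal diameter of a cluster formed by the loops of diameter less than $\eta$ tends to $0$ as $\eta\to0$.
\item If $|S|\le32$, and all dyadic squares of side length at most $32$ that contain $S$ are clear, then every cluster of $\cL$ that meets $2S$ has diameter at most $|S|/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with an observation. Suppose that loops of diameter at most $s/10$ form a cluster of diameter greater than $s/10$. Then no square of side length $s$ that meets this cluster is clear. To see this, grow a connected family from a loop that meets the square, one loop at a time, until its diameter first exceeds $s/10$.

For (a), we may use a soup in the whole plane and take $|S|=1$. Let $q_j$ be the probability that $S$ is not clear when only loops of diameter at least $2^{-10j}$ are kept. Off an event of probability $C\lambda$, all loops in $5S$ have diameter at most $2^{-10}/10$. In that case, by the observation, a cluster of diameter greater than $1/10$ gives two squares of side length $2^{-10}$ that are not clear and have disjoint five-fold enlargements. So $q_0\le C\lambda$ and $q_{j+1}\le C\lambda+Cq_j^2$. For small $\lambda$ this gives $\sup_jq_j\le2C\lambda$, and (a) follows.

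Statement (b) follows from (a), the observation, and Peierls' argument for the finitely dependent family of squares of side length comparable to $10\eta$. Statement (c) is trivial when $|S|=32$. If it holds for the dyadic parent of $S$, then a cluster that meets $2S$ has diameter at most $|S|/5$. It therefore lies in $5S$, and (c) holds for $S$.
\end{proof}

\subsection{Tame cut points}\label{subsec:gate}

Let $e$ be a Brownian excursion in $\mathbb D$ from $1$ to $-1$. Let $O_1$ and $O_2$ be the components of $\mathbb D\setminus e$ adjacent to the two half-circles. Their boundary arcs in $e$ are SLE$_{8/3}(2/3)$ curves~\cite{LSW03}, so they are Jordan domains. Let $\phi_j$ be a conformal or anticonformal map from the strip $\{0<\operatorname{Im}z<2\}$ onto $O_j$ that sends $\mathbb R$ into $e$ and $-\infty$ to $1$. There is a deterministic $a\in(0,1)$ such that, almost surely:
\begin{enumerate}[(E1)]
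\item the maps $\phi_1$ and $\phi_2$ are locally $a$-H\"older on the closed strip;
\item in every neighborhood of $1$, the cut points of $e$ have Hausdorff dimension greater than $a$.
\end{enumerate}
Property (E1) follows from the H\"older continuity of SLE$_{8/3}$ uniformizing maps~\cite[Theorem 5.2]{RS05}, by local absolute continuity and Schwarz reflection. For (E2), pass to the half-plane. By Vir\'ag~\cite{Vir03}, the half-plane capacities of $e[0,t]$ at cut times $t$ form the range of a $1/2$-stable subordinator. By Beurling's estimate, this capacity is locally H\"older in $t$. So the dimension of the cut times near $0$ has a deterministic positive lower bound. Kaufman's dimension doubling theorem~\cite{MP10} then gives (E2).

Every cut point $p$ lies on both boundary arcs, so $p=\phi_j(u_j(p))$ with $u_j(p)\in\mathbb R$. Put
\[ \Theta_p=\phi_1(u_1(p)+i[0,2])\cup\phi_2(u_2(p)+i[0,2]). \]
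This is a cross-cut of $\mathbb D$ that meets $e$ only at $p$. It depends continuously on $p$, and it shrinks to $1$ as $p\to1$.

\begin{lemma}\label{lem:gate}
For all sufficiently small $\lambda$, the following holds almost surely. Every neighborhood of $1$ contains a cross-cut $\Theta$ of $\mathbb D$ that separates $0$ from $1$, such that:
\begin{enumerate}[(a)]
\item $\Theta\cap\beta$ is a single point, which is tame for $\beta$;
\item after finitely many loops are discarded from $\cL$, no cluster meets both $\Theta$ and $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Until it leaves $B(1,1/2)$, the time reversal of the Brownian path with trace $\beta$ has a law equivalent to that of $e$. Neither path returns to $1$. So we may fix $\beta$ and assume that it coincides near $1$ with a trace $e$ satisfying (E1) and (E2). All sets below are taken well inside this neighborhood. By Frostman's lemma, there is a compact set $E$ of cut points, as close to $1$ as we like, that carries a probability measure $\nu$ with $\nu(B(w,r))\le Cr^a$.

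\textbf{Step 1: $\nu$-a.e.\ point is tame.} The averaging in this step is of the kind used in~\cite{JS00,KMS22}. For $\nu$-a.e.\ $p$, the image of $\nu$ under $u_1$ charges every open interval with endpoint $u_1(p)$. Fix such a $p$ and a small $t>0$. Choose compact sets $E_\pm\subset E$ of positive measure, with $u_1(E_-)<u_1(p)<u_1(E_+)$, on which $|u_j-u_j(p)|<t$ for $j=1,2$. For $p_\pm\in E_\pm$, let $J$ be the union over $j$ of the images under $\phi_j$ of the polygonal paths
\[ u_j(p_-)\ \to\ u_j(p_-)+it\ \to\ u_j(p_+)+it\ \to\ u_j(p_+). \]
Then $J$ is a Jordan curve. It surrounds $p$, because the half of $\Theta_p$ in $O_1$ crosses it exactly once. The union of all these curves is a compact set that avoids $p$ and shrinks to $p$ as $t\to0$. It therefore lies in a small annulus $A$ centered at $p$. We show that $A$ is fenced.

Let $f\in\cA(A,\beta)$ and $g=f\circ\phi_j$. There is $c>0$ such that $\phi_j(B(w,c\operatorname{Im}w))\subset A\setminus\beta$ for every non-real $w$ on the polygonal paths. Hence
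\[ |\nabla g(w)|\le C(\operatorname{Im}w)^{-1}\|\nabla g\|_{L^2(B(w,c\operatorname{Im}w))}. \]
This bounds the variation of $g$ on the horizontal segment by $C\|\nabla f\|_{L^2(A\setminus\beta)}$. For $u\in u_j(E_\pm)$, a Whitney decomposition gives
\[ \int_0^t|\nabla g(u+iy)|\,dy\le\sum_{I\ni u}g_I,\qquad\text{with}\quad\sum_Ig_I^2\le C\|\nabla f\|^2_{L^2(A\setminus\beta)}, \]
where $I$ ranges over dyadic intervals of length at most $1$. By (E1), $\nu(u_j\in I)\le C|I|^{a^2}$. So $\sum_I\nu(u_j\in I)^2<\infty$. By Cauchy--Schwarz, the $\nu$-average over $E_\pm$ of these vertical integrals, summed over $j$, is at most $C\|\nabla f\|_{L^2(A\setminus\beta)}$. Choose $p_\pm$ at which this sum does not exceed its average. Since $f$ is continuous at $p_\pm$, we get $\osc_Jf\le C\|\nabla f\|_{L^2(A\setminus\beta)}$. Thus $p$ is tame.

We replace $E$ by a compact subset of positive measure and normalize $\nu$ on it. We may then assume that every point of $E$ is tame.

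\textbf{Step 2: Counting squares.} For $p\in E$, let $T(p)$ be the set of dyadic squares $S$ with $|S|\le32$ such that $2S$ contains a point $w\in\Theta_p$ with $\dist(w,\beta)<|S|$. Suppose that all squares in $T(p)$ are clear. By Lemma~\ref{lem:sparse}(c), a cluster through a point $w\in\Theta_p$ has diameter at most $\dist(w,\beta)/5$. So no cluster meets both $\Theta_p$ and $\beta$.

In the rest of the proof, $C$ is universal, while $C'$ may depend on $\beta$, $E$ and $\nu$. We claim that for $p\in E$ and $\rho\le1$,
\begin{equation}\label{eq:count}
\#\{S\in T(p):5S\not\subset B(p,\rho)\}\le Ca^{-1}\log(1/\rho)+C' .
\end{equation}
Treat each half of $\Theta_p$ separately. The part coming from heights in $[1,2]$ stays uniformly away from $\beta$, so it contributes at most $C'$ squares. Cut the rest into the arcs $\alpha_m=\phi_j(u_j(p)+i[2^{-m-1},2^{-m}])$ for $m\ge0$. Put $d_m=\dist(\alpha_m,\partial O_j)\le\dist(\alpha_m,\beta)$. By Koebe's distortion theorem, $\diam\alpha_m\le Cd_m$ and $C^{-1}\le d_{m+1}/d_m\le C$.

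By (E1), the arcs with $m>m_0:=a^{-1}\log_2(1/\rho)+C'$ lie in $B(p,\rho/100)$. The squares they contribute to~\eqref{eq:count} have side length at least $\rho/10$, and there are at most $C$ of each size.

Now consider $m\le m_0$. Squares of side length $s$ come only from arcs with $d_m<s$. These arcs form runs of consecutive indices, and each run contributes at most $C(1+\sum d_m/s)$ squares, the sum being over the run. A run that does not start at $m=0$ starts with $d_m\ge s/C$. So the number of squares of side length $s$ is at most
\[ C+C\sum_{m\le m_0:\ d_m<s}d_m/s . \]
There are none unless $s\ge e^{-Cm_0}/C'$. Summing over dyadic $s$ gives at most $Cm_0+C'$ squares, which proves~\eqref{eq:count}.

\textbf{Step 3: A second moment bound.} Let $G_k(p)$ be the event that all squares in $T(p)$ of side length at least $2^{-k}$ are clear. For $p\ne p'$, put $\rho=|p-p'|/2$. The squares of $T(p)$ with $5S\subset B(p,\rho)$ are independent of the squares of $T(p')$ with $5S\subset B(p',\rho)$. We treat the remaining squares with the FKG inequality, Lemma~\ref{lem:sparse}(a) and~\eqref{eq:count}. This gives
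\[ \PP[G_k(p)\cap G_k(p')]\le C'|p-p'|^{-C\lambda/a}\,\PP[G_k(p)]\,\PP[G_k(p')] . \]
If $C\lambda<a^2$, the variables $\int\mathbf 1_{G_k(p)}\PP[G_k(p)]^{-1}d\nu(p)$ therefore have mean $1$ and second moments bounded in $k$. So the sets $\{p\in E:G_k(p)\text{ occurs}\}$ are non-empty with probability bounded below. They decrease in $k$. They are compact, because $\{p:S\in T(p)\}$ is open in $E$ for each $S$. Hence, with positive probability, all squares of $T(p)$ are clear for some $p\in E$.

The event that (b) holds for some $\Theta_p$ with $p\in E$ is unaffected by adding or removing finitely many loops. By Kolmogorov's zero--one law, it has probability $1$.
\end{proof}

\subsection{Concluding: Proof of Lemma~\ref{lem:thin}}

Fix $\lambda_0>0$ for which Lemmas~\ref{lem:sparse} and~\ref{lem:gate} hold, and let $\cL$ have intensity $\lambda_0$. Define $\beta^\eta$ as in~\eqref{eq:beta}, using only the loops of $\cM$ of diameter less than $\eta$. Let $\Delta_\eta$ be the supremum of the diameters of the walls of $\beta^\eta\cup F$, over all finite unions $F$ of loops of $\cL$ of diameter less than $\eta$.

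\begin{lemma}\label{lem:one-strand}
Almost surely, $\Delta_\eta\to0$ as $\eta\to0$.
\end{lemma}

\begin{proof}
For rational $t>0$, put $\mathbb D_t=\mathbb D\setminus\xi[0,t]$. Let $\beta_t$ be the union of $\xi[t,\infty]$ and the loops of $\cM$ in $\mathbb D_t$ that meet it. By the conformal Markov property of SLE$_2$ and the conformal invariance of soups, $\beta_t$ and the loops of $\cL$ in $\mathbb D_t$ form a conformal image of a copy of $(\beta,\cL)$. So a.s.\ Lemma~\ref{lem:gate} holds in every $\mathbb D_t$, with the tip $\xi(t)$ in place of $1$.

Suppose that $\eta_k\to0$ and that $X_k$ is a wall of $\beta^{\eta_k}\cup F_k$, with $\diam X_k$ bounded below. By Lemma~\ref{lem:sparse}(b), the clusters of $F_k$ have diameter $o(1)$. As $X_k$ is connected, for large $k$ each cluster that meets $X_k$ also meets $\beta^{\eta_k}$. So $X_k$ lies within distance $o(1)$ of $\xi$. Along a subsequence, it converges in the Hausdorff metric to an arc $\xi[t_1,t_2]$ with $t_1<t_2$.

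Fix a rational $t\in(t_1,t_2)$, and take a cross-cut $\Theta$ of $\mathbb D_t$ from Lemma~\ref{lem:gate}. The arc $\xi(t,\infty]$ must cross $\Theta$, so the point $p$ at which $\Theta$ meets $\beta_t$ is $\xi(u)$ for some $u>t$. We take $\Theta$ so close to the tip that $u<t_2$. Fix $t<u_1<u<u_2<t_2$. Then $\xi(u_1)$ and $\xi(u_2)$ lie on opposite sides of $\Theta$.

Extend $\xi^{-1}$ to a continuous map $\CC\to[0,\infty]$. For large $k$, the continuum $X_k$ has a subcontinuum $X_k'$ whose image under this map is $[u_1,u_2]$. These subcontinua converge to $\xi[u_1,u_2]$. So they eventually lie in a fixed compact subset of $\mathbb D_t$ and meet $\Theta$.

Let $F_k'$ be the union of the loops of $F_k$ that lie in $\mathbb D_t$. For large $k$, none of them is among the loops discarded in Lemma~\ref{lem:gate}(b), and by locality $X_k'$ is a wall of $\beta_t\cup F_k'$. It is too large to lie in a cluster of $F_k'$, so it lies in the component of $\beta_t\cup F'_k$ that contains $\beta_t$. By Lemma~\ref{lem:gate}(b), this component meets $\Theta$ only at $p$, and $p\notin F_k'$. Hence $p\in X_k'$. But $p$ is tame for $\beta_t$, and so for $\beta_t\cup F_k'$ by locality. This is a contradiction.
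\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
Write the strands as $\sigma_i(\beta_i)$, where $\sigma_i\in\mathfrak S$ and the $\beta_i$ are built from independent copies $(\xi_i,\cM_i)$ of $(\xi,\cM)$. Let $K'$ be the union of the sets $\sigma_i(\beta_i^\eta)$ and of the soup loops with diameter in $[\rho,\eta)$. Then $K'\subset K$. Moreover, $K'$ has the law of $K$ conditioned on the event that neither the $\cM_i$ nor the soup loops of diameter at least $\rho$ include a loop of diameter at least $\eta$. This event has probability at least $c(n,\eta)>0$, which gives the bound on the law. It remains to choose $\eta=\eta(n,\delta)$. If there is no strand, Lemma~\ref{lem:sparse}(b) suffices.

For $i\ne j$, the arc $\sigma_j(\xi_j)$ a.s.\ misses a countable dense subset of the independent arc $\sigma_i(\xi_i)$. So their intersection is compact and totally disconnected, and the same is true of the union of these finitely many intersections. Let $Y_s$ be the set of points within distance $s$ of at least two of the arcs. If $s\to0$ and the maps $\sigma_i$ converge, then every Hausdorff limit of continua in $Y_s$ lies in this union for the limiting maps, and is therefore a point. By compactness of $\mathfrak S$, there is thus $s=s(n,\delta)\in(0,1)$ such that, for all endpoints, with probability at least $1-\delta/2$ the set $Y_s$ contains no continuum of diameter at least $1$.

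On this event, a wall of $K'$ of diameter at least $1$ contains a point $w\notin Y_s$. It then contains a continuum $X\subset\overline{B(w,s/3)}$ of diameter at least $s/3$. If $\eta$ is small compared with $s$, the disk $B(w,s/2)$ meets at most one of the sets $\sigma_i(\beta_i^\eta)$. By locality, $X$ is a wall of the union of a single $\sigma_i(\beta_i^\eta)$ and finitely many soup loops of diameter less than $\eta$. The maps in $\mathfrak S$ are uniformly bi-Lipschitz, and $\sigma_i^{-1}$ takes the soup to a soup in $\mathbb D$ of intensity at most $\lambda_0$. So the probability that such an $X$ exists is at most $n\,\PP[\Delta_{C\eta}\ge s/C]$. By Lemma~\ref{lem:one-strand}, this is at most $\delta/2$ for small $\eta$.
\end{proof}

\section{Open problems}\label{sec:open}

\subsubsection*{Other Sobolev exponents}

Theorem~\ref{thm:main} implies that the trace is removable for continuous $W^{1,p}$ functions for every $p\ge2$. Section~\ref{sec:criterion} uses both the Hilbert space structure and the conformal invariance of the Dirichlet energy, so it says nothing about smaller $p$.

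\begin{prob}
Is $B[0,1]$ almost surely non-removable for continuous $W^{1,p}$ functions for every $p<2$?
\end{prob}

\subsubsection*{Loop soup clusters}

Lemma~\ref{lem:gate} was proved only for small intensities. In addition, our verification of (H2) used the explicit law of the duration of a single loop.

\begin{prob}
For which intensities $\lambda\in(0,1/2]$ is the closure of a loop soup cluster conformally removable?
\end{prob}

\end{document}
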